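\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\usepackage[colorlinks,citecolor=black,urlcolor=black]{hyperref}

\newtheorem{theor}{Theorem}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathbb X}
\newcommand{\e}{\varepsilon}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\Ld}{\operatorname{L}}
\newcommand{\pp}{\mathsf p}
\newcommand{\ee}{\mathsf e}
\newcommand{\nn}{\mathsf n}
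\newcommand{\ff}{\mathbf f}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}
\def\dbar{\,{{\mathchar'26\mkern-12mud}}}

\title[Resonances of Gaussian random Schr\"odinger operators]{Resonances and all-time decay for Gaussian random Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $-\triangle+\lambda V$ on $\R^d$, $d\ge1$, for a stationary Gaussian potential whose covariance is smooth, decays exponentially, and has positive integral. At fixed small~$\lambda$, we prove a limiting absorption principle for the Floquet--Bloch fibers, without the Wiener chaos truncation used by Duerinckx and Shirley. It follows that the exponential decay law of the averaged wavefunction holds uniformly for all times, with the optimal error $O(\lambda^2)$, and that the density of states is smooth in the bulk of the free spectrum. We also address the two resonance conjectures of these authors. The local one is true for dilation-analytic covariances in every dimension, but false for a generic smooth compactly supported covariance on $\R^3$. The global one is false in every dimension $d\ge2$.
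\end{abstract}

\maketitle

\section{Introduction}
\subsection{General overview}
Let $V$ be a stationary centered Gaussian field on $\R^d$, and let $u_\lambda^t=e^{-itH_\lambda}u^\circ$ be the flow of $H_\lambda=-\triangle+\lambda V$ with deterministic data. At weak coupling, scattering should damp each Fourier mode of the averaged wave,
\begin{equation}\label{eq:law}
\E\big[\widehat u_\lambda^t(k)\big]\,\approx\,e^{-it|k|^2}e^{-\lambda^2t(\alpha_k+i\beta_k)}\,\widehat u^\circ(k),
\end{equation}
at the rate $\alpha_k>0$ given by Fermi's Golden Rule.

The rigorous theory of this regime mostly concerns finite times. The kinetic scale $t\sim\lambda^{-2}$ was treated by Spohn~\cite{Spohn} and Erd\H os and Yau~\cite{EY}, and for~\eqref{eq:law} by Chen, Komorowski and Ryzhik~\cite{CKR}. The works~\cite{ESY,Hern,BDH} on quantum diffusion reach times $\lambda^{-2-\eta}$ for some $\eta>0$. At fixed $\lambda$, the recent preprint~\cite{OAI} obtains absolutely continuous spectrum for the lattice model with uniform site potentials in dimension $d\ge3$; its theorem concerns the spectral type and not~\eqref{eq:law}. Poirot~\cite{Poirot} controlled the averaged Green function inside the free spectrum in dimension~$2$, provided that the potential has an infrared cut-off. The density of states is known to be locally bounded for Gaussian potentials~\cite{FHLM}, and to be analytic or smooth at strong disorder or in the localized regime~\cite{CFS,DKM}. See~\cite{FH} for its continuity at weak disorder on the lattice.

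Our starting point is the spectral approach of Duerinckx and Shirley~\cite{DS}. They decompose $H_\lambda$ into fibers $H_{k,\lambda}$ acting on the probability space, so that~\eqref{eq:law} describes the dissolution of an embedded eigenvalue. Their main theorem~\cite[Theorem~4]{DS} is a Mourre estimate for $H_{k,\lambda}$ truncated to Wiener chaoses of order $\lesssim\lambda^{-2}$. It yields~\eqref{eq:law} with an error $o(1)$ for $t\le s_0\lambda^{-2}$, cf.~\cite[Corollary~5]{DS}. For the untruncated operator they formulate two conjectures, (LRC) and~(GRC), on the existence of a true resonance.

In this paper we remove the truncation and the restriction on time, and we show that the validity of~(LRC) depends on the analyticity of the covariance.

\subsection{Summary of our approach and results}
We do not prove a Mourre inequality for $H_{k,\lambda}$. We prove directly what it would deliver, namely smooth boundary values for the resolvent on the orthogonal complement of constants. The obstruction found in~\cite{DS} is that dilations change a Gaussian potential by an unbounded amount. We let them act on the covariance instead, in three steps.

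First, we write the resolvent as the Laplace transform of a memory kernel $\sigma(t)$ for a wave equation with speed~$1$. This kernel is an entire function of the covariance. For \emph{complex} covariances near the true one, we show that it grows at most like $e^{\e t}$ when $\lambda$ is small. The proof shifts the potential in the imaginary direction at the rare places where this is needed. Such shifts are classical at strong disorder~\cite{CFS}, and our condition $\int\Cc>0$ on the covariance~$\Cc$ plays the role of Ruelle's superstability~\cite{Ruelle}.

Second, for \emph{real} covariances, we show that $\sigma$ propagates at speed close to~$\frac13$. We use a Combes--Thomas weight~\cite{CT} on Fock space built from the extreme positions of the bosons. This idea comes from~\cite[Section~5.6]{DS}, see also~\cite{DS2}. What we add is that the commutator of such a weight with $V$ is bounded, and not only bounded relative to the square root of the number operator.

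Third, we interpolate between these two bounds along a complex curve of covariances. By scaling, this controls $\sigma$ at complex times, and the time integral can be deformed as in the method of complex dilations~\cite{AC}.

Sections~\ref{sec:wave}--\ref{sec:res} carry out these steps, Section~\ref{sec:proofs} draws the consequences, and Section~\ref{sec:fail} contains the counterexamples.

\subsection*{Notation}
\begin{enumerate}[$\bullet$]
\item We set $\widehat f(q)=\int e^{-iq\cdot x}f(x)\,dx$ and $\dbar q=(2\pi)^{-d}dq$. For $q\in\C^d$, we write $q^2=q\cdot q$ without complex conjugation. We set $x_\pm=\max\{\pm x,0\}$.
\item Constants $C$, and those implicit in $\lesssim$ and $O(\cdot)$, may change from line to line. They never depend on $t$ or $\lambda$.
\item The \emph{two-constants theorem} is the bound of $\log|F|$, for holomorphic $F$, by the harmonic extension of its boundary values.
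\end{enumerate}

\section{Main results}
\subsection{Framework}
Let $V$ be a real stationary centered Gaussian field on $\R^d$, $d\ge1$, with covariance $\Cc$, and let it generate the $\sigma$-algebra of $(\Omega,\mathbb P)$. Our standing assumption is the following.
\begin{enumerate}
\item[(H)] $\Cc$ is smooth, $\int_{\R^d}\Cc>0$, and there is $m>0$ such that $e^{m|x|}\partial^\alpha\Cc$ is bounded for every $\alpha$.
\end{enumerate}
This covers the covariances $\Cc\in C^\infty_c(\R^d)$ of~\cite[Theorem~4]{DS}, except those with $\int\Cc=0$. Some statements also require dilation analyticity, which holds for instance for $\Cc(x)=e^{-|x|^2}$.
\begin{enumerate}
\item[(A)] In addition to (H), $\Cc$ is entire and there is $\theta>0$ such that, for every $b>0$, the function $e^{m|x|}\Cc(x+iy)$ is bounded on $\{|y|\le\theta|x|+b\}$.
\end{enumerate}

Random variables are identified with their stationary extensions. Let $\pp=\frac1i\nabla^{\rm st}$ be the generator of translations on $\Ld^2(\Omega)$, let $\Pi=1-\E$, and set
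\[H_{k,\lambda}=(k+\pp)^2-|k|^2+\lambda V.\]
This operator is essentially self-adjoint on finite sums of Wiener chaoses in the domain of~$\pp^2$, cf.~\cite[Section~5.6]{DS}. Since $H_{k,\lambda}1=\lambda V$, it differs from $\Pi H_{k,\lambda}\Pi$ by a bounded operator of rank two. By~\cite[Section~3]{DS}, the operator $H_\lambda$ on $\Ld^2(\R^d\times\Omega)$ is the direct integral of the fibers $H_{k,\lambda}+|k|^2$, and
\begin{equation}\label{eq:fiber}
\E\big[\widehat u_\lambda^t(k)\big]=e^{-it|k|^2}\big\langle1,e^{-itH_{k,\lambda}}1\big\rangle\,\widehat u^\circ(k).
\end{equation}
Let $\Pc(\Omega)$ be the dense subspace of polynomials in the variables $V(x)$, $x\in\R^d$. For $\phi,\phi'\in\Pc(\Omega)$ and $\Im z>0$, the reduced resolvent and the self-energy are
\[R_{k,\lambda}^{\phi',\phi}(z)=\big\langle\Pi\phi',(\Pi H_{k,\lambda}\Pi-z)^{-1}\Pi\phi\big\rangle,\qquad\Sigma_{k,\lambda}=R_{k,\lambda}^{V,V}.\]
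For $k\ne0$, we define $\alpha_k+i\beta_k=\frac1i\Sigma_{k,0}(i0)$. Since $\widehat\Cc(0)>0$, we have
\[\alpha_k=\pi\int_{\R^d}\widehat\Cc(q-k)\,\delta(|q|^2-|k|^2)\dbar q>0.\]

\subsection{Limiting absorption and the decay law}
The first result replaces the truncated Mourre estimate of~\cite[Theorem~4]{DS}, which is stated for energies above $-\frac34|k|^2$.

\begin{theor}[Limiting absorption without truncation]\label{th:LAP}
Assume \emph{(H)}, and let $S$ be a compact subset of $\{(k,E):E>-\frac89|k|^2\}$. There are $\lambda_0,\eta_0>0$ with the following properties.
\begin{enumerate}[(i)]
\item For all $\phi,\phi'\in\Pc(\Omega)$, the function $R^{\phi',\phi}_{k,\lambda}(E+i\eta)$ and all its derivatives in $(k,\lambda,E,\eta)$ are bounded for $(k,E)\in S$, $|\lambda|\le\lambda_0$, $0<\eta\le\eta_0$. In particular, it extends smoothly to $\eta=0$.
\item If $S$ avoids $\{k=0\}$ and $0<\lambda\le\lambda_0$, the spectrum of $H_{k,\lambda}$ is purely absolutely continuous in $\{E:(k,E)\in S\}$.
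\end{enumerate}
\end{theor}

\begin{theor}[Decay law for all times]\label{th:decay}
Assume \emph{(H)}, and let $K\subset\R^d\setminus\{0\}$ be compact.
\begin{enumerate}[(i)]
\item For all $k\in K$ and $\lambda>0$,
\[\sup_{t\ge0}\Big|\big\langle1,e^{-itH_{k,\lambda}}1\big\rangle-e^{-\lambda^2t(\alpha_k+i\beta_k)}\Big|\le C_K\lambda^2.\]
The order $\lambda^2$ is optimal as $\lambda\downarrow0$.
\item There is $r_0>0$ such that the following holds for every $\chi\in C^\infty_c(-r_0,r_0)$ equal to $1$ near $0$, every $n\ge0$, and all small enough $\lambda>0$. For $k\in K$ there are $z_*=\lambda^2(\beta_k-i\alpha_k)+O(\lambda^4)$ and $a_*=1+O(\lambda^2)$ with
\[\Big|\big\langle1,e^{-itH_{k,\lambda}}\chi(H_{k,\lambda})1\big\rangle-a_*e^{-itz_*}\Big|\le C_{K,\chi,n}\,\lambda^2(1+t)^{-n}\qquad\text{for all }t\ge0.\]
\end{enumerate}
\end{theor}

By~\eqref{eq:fiber}, the law~\eqref{eq:law} thus holds in $\Ld^2(\R^d)$, uniformly in $t\ge0$. The error is $O(\lambda^2)$ if $\widehat u^\circ$ is supported in $K$, and it is $o(1)$ for every $u^\circ\in\Ld^2(\R^d)$. The method also applies to the density of states.

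\begin{cor}[Density of states]\label{cor:dos}
Let $J\subset(0,\infty)$ be a compact interval. For all small enough $\lambda$, the density of states of $H_\lambda$ is $C^\infty$ on $J$ under \emph{(H)}, and real-analytic on $J$ under~\emph{(A)}.
\end{cor}

\subsection{The resonance conjectures}
We recall the conjectures of~\cite[Section~2.4]{DS} for a compact set $K\subset\R^d\setminus\{0\}$.
\begin{enumerate}
\item[(LRC)] There are $\lambda_0,M>0$, points $z_{k,\lambda}$ in the disc $\{|z|\le1/M\}$, and linear functionals $\Psi^\pm_{k,\lambda}$ on $\Pc(\Omega)$, such that for $k\in K$, $0\le\lambda<\lambda_0$, $\phi,\phi'\in\Pc(\Omega)$ and $\Im z>0$,
\[\qquad\big\langle\phi',(H_{k,\lambda}-z)^{-1}\phi\big\rangle=\frac{\overline{\Psi^+_{k,\lambda}(\phi')}\,\Psi^-_{k,\lambda}(\phi)}{z_{k,\lambda}-z}+\zeta_{k,\lambda}^{\phi',\phi}(z).\]
Here $\zeta^{\phi',\phi}_{k,\lambda}$ is holomorphic on $\{\Im z>0\}\cup\{|z|<1/M\}$, and all these objects are continuous in $(k,\lambda)$.
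\item[(GRC)] In addition, for some $\rho<2$, the remainder is holomorphic for $\Im z>-\lambda^\rho/M$ and is bounded by $\lambda^{-M}$ for $|\Im z|\le\lambda^\rho/(2M)$.
\end{enumerate}
Continuity is understood for fixed $\phi,\phi'$ and locally uniformly in $z$, as it is used in~\cite[Section~6.1]{DS}.

\begin{theor}[Existence of the resonance]\label{th:LRC}
Under \emph{(A)}, Conjecture \emph{(LRC)} holds for every $d\ge1$ and every $K$, with $z_{k,\lambda}=\lambda^2(\beta_k-i\alpha_k)+O(\lambda^4)$.
\end{theor}

The resonant-mode expansion of~\cite[Corollary~6(i)]{DS} is therefore unconditional under~(A). The next result shows that Theorem~\ref{th:LRC} can neither be made global nor be extended to~(H).

\begin{theor}[Counterexamples]\label{th:fail}\mbox{}
\begin{enumerate}[(i)]
\item Assume \emph{(H)} and $d\ge2$. Then \emph{(GRC)} fails whenever $K$ has nonempty interior.
\item Let $\Yc$ be the set of smooth covariances on $\R^3$ supported in $\{|x|\le2\}$, with the $C^\infty$ topology, and let $k\ne0$. The set of $\Cc\in\Yc$ for which \emph{(LRC)} holds with $K=\{k\}$ is meagre.
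\end{enumerate}
\end{theor}

Since $\Yc$ is complete and (H) holds on a dense open subset, a generic $\Cc\in\Yc$ obeys Theorems~\ref{th:LAP} and~\ref{th:decay} but not~(LRC).

\begin{rem}[What is not proved]
We do not treat covariances with $\int\Cc=0$ or non-Gaussian potentials. We leave open (GRC) for $d=1$ and the analogue of Theorem~\ref{th:fail}(ii) for $d\ne3$. Our results concern the average of a single propagator, so they give no information on quantum diffusion or on the almost sure spectral type on~$\Ld^2(\R^d)$.
\end{rem}

\section{An auxiliary wave equation}\label{sec:wave}
\subsection{Complex Gaussian fields}
Set $a=\min\{\frac12,\frac m{10}\}$ and $\gamma(q)=(1+q^2)^{-d}$. Let $\X$ be the space of bounded holomorphic functions on the tube $\{q\in\C^d:|\Im q|<a\}$, with the supremum norm $\|\cdot\|$. On this tube $|\gamma(q)|$ is comparable to $\gamma(\Re q)$.

A \emph{symbol} is a matrix $\ff=(f_{jl})_{0\le j,l\le r}$ with entries in $\X$ and $f_{jl}(q)=f_{lj}(-q)$. A \emph{realization} of $\ff$ is a complex-valued stationary centered Gaussian field $(Z_0,\ldots,Z_r)$ with
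\[\E[Z_j(x)Z_l(0)]=\int_{\R^d}e^{iq\cdot x}\gamma(q)^2f_{jl}(q)\dbar q.\]
There is no complex conjugation here, so every symbol has a realization. Indeed, let $\zeta_j=(\xi_j+i\xi_j')/\sqrt2$ with independent real white noises $\xi_j,\xi_j'$. For any $s>0$ we may take
\begin{equation}\label{eq:real}
Z_0=\sqrt s\,\gamma\zeta_0+\frac{\gamma f_{00}}{2\sqrt s}\bar\zeta_0,\qquad
Z_j=\frac{\gamma f_{j0}}{\sqrt s}\bar\zeta_0+\gamma\zeta_j+\frac12\sum_{l=1}^r\gamma f_{jl}\bar\zeta_l\quad(j\ge1),
\end{equation}
where functions act as Fourier multipliers. These fields have continuous sample paths. The field $Z_0$ will be the potential, and the others will form the test vectors
\[\phi=\Pi(Z_1\cdots Z_{r'}),\qquad\phi'=\Pi(Z_{r'+1}\cdots Z_r),\qquad1\le r'<r.\]
We write $C_\ff$ for constants that may depend on $r$ and on an upper bound for $\max_{j,l}\|f_{jl}\|$. No smallness condition below will depend on these data.

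\subsection{The memory kernel}
On $\C^{1+d}$, let $P$ be the projection onto the first basis vector~$\ee$, and set
\[\Dc(q)=\begin{pmatrix}0&q^T\\q&0\end{pmatrix},\qquad G_s(q)=\langle\ee,e^{-is\Dc(q)}\ee\rangle=\cos\big(s\sqrt{q^2}\big).\]
Since $\|\Dc(b)\|=|b|$ for real $b$, we have $|G_s(q)|\le e^{s|\Im q|}$. Eliminating the last $d$ components gives
\begin{equation}\label{eq:elim}
\big\langle\ee,(\Dc(q)+WP-\kappa)^{-1}\ee\big\rangle=\kappa\,(q^2+\kappa W-\kappa^2)^{-1},
\end{equation}
also when $q$ and $W$ are operators. For $t\ge0$, $k\in\C^d$ and $\mu\in\C$, we abbreviate $G_s=G_s(k+\pp)$ and define
\[\sigma^\circ(t,k,\mu;\ff)=\sum_{n\ge0}(-i\mu)^n\int_{s_0+\ldots+s_n=t}\E\big[\phi'\,G_{s_n}Z_0G_{s_{n-1}}\cdots Z_0G_{s_0}\phi\big]\,ds,\]
where all $s_j\ge0$. The \emph{memory kernel} $\sigma(t,k,\mu;\ff)$ is the same series with $Z_0$ replaced by $\Pi Z_0\Pi$.

By Wick's formula, the $n$th term is a sum over pairings of $n+r$ fields. Each pair contributes an integral against some $\gamma^2f_{jl}$, and each time interval contributes a cosine. In $\sigma$, the pairings that occur are those in which every interval lies under at least one pair. At most $r$ of the vertices $Z_0$ are paired with the test vectors. Summing over the pairings of the others gives
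\begin{equation}\label{eq:crude}
|\sigma|+|\sigma^\circ|\le C_\ff(1+|\mu|t)^r\exp\big(t|\Im k|+C|\mu|^2\|f_{00}\|t^2\big).
\end{equation}
Hence $\sigma$ and $\sigma^\circ$ do not depend on the realization, and they are entire in $(k,\mu,\ff)$.

Let $\Pi_N$ be the projection onto the Wiener chaoses of orders $1,\ldots,N$, and set
\[\mathcal A_N(k)=\Pi_N\big(\Dc(k+\pp)+\mu Z_0P\big)\Pi_N,\qquad\sigma_N(t)=\E\big[\phi'\,\langle\ee,e^{-it\mathcal A_N(k)}\phi\,\ee\rangle\big].\]
By Dyson's formula, $\sigma_N$ keeps those terms of $\sigma$ with at most $N$ pairs above each interval. Therefore $\sigma_N(t)\to\sigma(t)$ as $N\uparrow\infty$.

\section{Long-time bounds on the memory kernel}\label{sec:bounds}
Fix $\Lambda\ge1$. We call $c\in\X$ a \emph{base symbol} if it is even, nonnegative on $\R^d$, and satisfies $\|c\|\le\Lambda$ and $c(0)\ge1/\Lambda$. In this section constants may depend on $d,a,\Lambda$, and $C_\ff$ may also depend on $\e$.

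\subsection{Complex covariances}
The following lemma replaces the term $t^2$ in~\eqref{eq:crude} by a small multiple of $t$.

\begin{lem}\label{lem:complex}
There is $s_*\in(0,1]$ such that for every $\e>0$ there is $\mu_\e>0$ with the following property. If $c$ is a base symbol, $\|f_{00}-c\|\le s_*$, $0\le\mu\le\mu_\e$ and $|\Im k|\le1$, then
\[|\sigma(t,k,\mu;\ff)|\le C_\ff\,e^{t(|\Im k|+\e)}.\]
\end{lem}

\begin{proof}
We use the realization $(V_c+Y_0,Y_1,\ldots,Y_r)$, where $V_c$ is real with symbol $c$, and where $Y$ is an independent realization of the remainder, given by~\eqref{eq:real} with $s=s_*$. Set $Q=[0,1]^d$.

\step1 Imaginary shifts.\\
We have $c\ge1/(2\Lambda)$ on a small ball around $0$ whose radius depends only on $\Lambda$. Fix a Schwartz function $\psi\ge0$ with $\psi\ge1$ on $Q$ and with $\widehat\psi$ supported in this ball. Given finitely many numbers $b_x\ge0$, $x\in\Z^d$, the function $h=\sum_xb_x\psi(\cdot-x)$ is at least $b_x$ on $x+Q$. Its Cameron--Martin norm satisfies
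\[\|h\|_c^2=\int\frac{|\widehat h|^2}{\gamma^2c}\dbar q\le A\sum_xb_x^2,\]
with $A$ independent of $s_*$. Let $F$ be a functional such that $\zeta\mapsto F(V_c+\zeta h)$ is entire and bounded by $Ce^{C|\zeta|}$. Continuing the Cameron--Martin formula to $\zeta=-i$, we get
\begin{equation}\label{eq:CM}
|\E F(V_c)|\le e^{\frac12\|h\|_c^2}\,\E|F(V_c-ih)|.
\end{equation}

\step2 Large values of $\Im Y_0$.\\
Set $\eta_x=\sup_{x+Q}|\Im Y_0|$. We claim that, if $s_*$ is small enough, for every $\delta>0$ there is $B$ such that
\begin{equation}\label{eq:expmom}
\E\exp\Big(A\sum_{x\in X}(\eta_x-B)_+^2\Big)\le e^{\delta|X|}\qquad\text{for all finite }X\subset\Z^d.
\end{equation}
The real field $\Im Y_0$ has spectral density at most $Cs_*\gamma^2$. Let $g$ be the inverse Fourier transform of $\gamma$ multiplied by a nonzero positive definite function in $C^\infty_c(\R^d)$. Then $g$ has compact support and $\widehat g$ is comparable to $\gamma$. Hence, for a white noise $\xi$, the field $C\sqrt{s_*}\,g*\xi$ has the law of the sum of $\Im Y_0$ and an independent centered field. The functional in~\eqref{eq:expmom} is convex, so by Jensen's inequality it suffices to prove the claim for $C\sqrt{s_*}\,g*\xi$.

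This field has finite range. Split $\Z^d$ into a fixed number $n_0$ of classes within which the $\eta_x$ are independent. H\"older's inequality bounds the left-hand side of~\eqref{eq:expmom} by
\[\big(\E\exp(n_0A(\eta_0-B)_+^2)\big)^{|X|/n_0}.\]
For small $s_*$, Fernique's theorem gives $\E\exp(n_0A\eta_0^2)<\infty$. The claim follows by dominated convergence as $B\uparrow\infty$.

\step3 Bound on $\sigma^\circ$.\\
For a continuous complex function $W$ on $\R^d$, let $U_t$ be the propagator of the symmetric hyperbolic system $i\partial_tv=(\Dc(\frac1i\nabla)+WP)v$. It has speed $1$, and $\partial_t\|v\|_{\Ld^2}^2=2\int\Im W\,|Pv|^2$. Take $W=\mu(V_c+Y_0)$. Dyson's formula and stationarity give
\[\sigma^\circ(t)=\E\int_Qe^{-ik\cdot x}\phi'(x)\,\big\langle\ee,U_t(e^{ik\cdot}\phi\,\ee)(x)\big\rangle\,dx.\]
The data may be restricted to $\{|x|\le t+\sqrt d\}$. Summation and expectation commute, since local suprema of $|W|$ have all exponential moments.

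Let $L\ge1$ be an integer and $n=\lceil t/L\rceil$. Write $U_t=(U_{t/n})^n$, and insert before each factor the partition of $\R^d$ into cubes of side $L$. By finite speed, consecutive cubes must touch, so at most $3^{dn}$ sequences of cubes contribute. The term associated with one sequence depends on $W$ only in $X+Q$, for a deterministic set $X\subset\Z^d$ with $|X|\le n(3L)^d$.

For this term we condition on $Y$ and apply~\eqref{eq:CM} with $b_x=(\eta_x-B)_+$, $x\in X$. The shift does not affect $\phi$ and $\phi'$, which are functions of $Y$. After the shift we have $\Im W\le\mu B$ on $X+Q$, so the product of the propagators has norm at most $e^{\mu Bt}$. We then average over $Y$, using the Cauchy--Schwarz inequality and~\eqref{eq:expmom}, and obtain
\[|\sigma^\circ(t)|\le C_\ff(1+t)^{\frac d2}\,3^{dn}\exp\big(t|\Im k|+\mu Bt+\delta n(3L)^d\big).\]
Choosing successively $L$ large, $\delta$ small and $\mu_\e$ small, we conclude that
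\begin{equation}\label{eq:circ}
|\sigma^\circ(t)|\le C_\ff\,e^{t(|\Im k|+\e/2)}.
\end{equation}

\step4 Conclusion.\\
We now display the test vectors as subscripts, with $0$ standing for $Z_0$. The bound~\eqref{eq:circ} also holds when $\phi$ or $\phi'$ is $Z_0$, as we may add to the symbol a copy of its row and column~$0$. For $\sigma^\circ_{0,0}$, the constant depends only on $\Lambda$ and $\e$. Insert $1=\Pi+\E$ in each time interval of $\sigma^\circ$ and stop at the first occurrence of $\E$. This yields
\[\sigma_{\phi',\phi}=\sigma^\circ_{\phi',\phi}+\mu^2\,\sigma^\circ_{\phi',0}*G_\cdot(k)*\sigma_{0,\phi},\]
with convolutions in time. Convolution with $\sigma^\circ_{0,0}*G_\cdot(k)$ is bounded by some $C_\e$ for the norm $\sup_te^{-t(|\Im k|+\e)}|\cdot|$, on any time interval $[0,T]$. If $\mu_\e^2C_\e\le\frac12$, the identity with $\phi'=Z_0$ gives the desired bound for $\sigma_{0,\phi}$. It then gives it for $\sigma_{\phi',\phi}$.
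\end{proof}

\subsection{Real covariances}
When $f_{00}$ is positive, the factor $e^{t|\Im k|}$ can be improved.

\begin{lem}\label{lem:real}
There is $\Lambda_1\ge1$ with the following property. If $0<\delta\le1$, $\|f_{00}\|\le2\Lambda$, $f_{00}\ge\delta^2$ on $\R^d$, $|\Im k|\le\delta/\Lambda_1$ and $\mu\ge0$, then
\[|\sigma(t,k,\mu;\ff)|\le C_\ff\,\delta^{-2r}\exp\Big(t|\Im k|\big(\tfrac13+\Lambda_1\mu\big)\Big).\]
\end{lem}

\begin{proof}
\step1 A localized realization with $Z_0$ real.\\
Set $f=f_{00}-\frac12\delta^2$. This function is nonnegative on $\R^d$ and has bounded second derivatives, so $|\nabla f|\lesssim\sqrt f$ there. For real $q$ and $|b|\le2\delta/\Lambda_1$, we deduce
\[|f(q+ib)-f(q)|\lesssim|b|\sqrt{f(q)}+|b|^2.\]
As $f\ge\frac12\delta^2$, the left-hand side is at most $\frac12f(q)$ if $\Lambda_1$ is large. Then $\sqrt f$ is holomorphic on this thinner tube, and $|\sqrt f(q+ib)-\sqrt f(q)|\lesssim|b|$. With independent real white noises $\xi,\xi'$, we take
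\[Z_0=\gamma\sqrt f\,\xi+\frac\delta{\sqrt2}\gamma\xi',\qquad Z_j=\frac{\sqrt2}\delta\gamma f_{j0}\xi'+Y_j\quad(j\ge1).\]
Here $Y$ is an independent realization, as in~\eqref{eq:real}, of $f_{jl}(q)-2\delta^{-2}f_{j0}(q)f_{l0}(-q)$. Each $Z_j(0)$ is the integral of a vector-valued kernel $g_j(y)$ against a finite family of real white noises. By Plancherel's theorem, for $|b|\le2\delta/\Lambda_1$,
\begin{equation}\label{eq:kernels}
\|(e^{|b\cdot y|}-1)g_0\|_{\Ld^2}\lesssim|b|,\qquad\|e^{|b\cdot y|}g_j\|_{\Ld^2}\le C_\ff\,\delta^{-2}.
\end{equation}

\step2 The weight.\\
We identify the $n$th chaos with symmetric functions of $y_1,\ldots,y_n\in\R^d$, suppressing the finite index that labels the noises. Then $\pp=i\sum_j\nabla_{y_j}$, and $Z_0$ is the sum of the creation operator
\[(a^*v)(y_1,\ldots,y_n)=\frac1{\sqrt n}\sum_{j=1}^ng_0(y_j)\,v\big((y_l)_{l\ne j}\big)\]
and of its adjoint. Let $b=\Im k$, and let $\Psi$ act on the $n$th chaos as multiplication by
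\[\Psi(y_1,\ldots,y_n)=\tfrac23\Big(\max_j(b\cdot y_j)_+-\max_j(b\cdot y_j)_-\Big).\]
For $n\ge1$, the sum $\sum_j\nabla_{y_j}\Psi$ equals $\frac23b$ or $\frac43b$ almost everywhere. Hence
\begin{equation}\label{eq:third}
\Big|b-\sum_j\nabla_{y_j}\Psi\Big|=\tfrac13|b|.
\end{equation}
Removing $y_j$ changes $\Psi$ by at most $|b\cdot y_j|$. It does not change $\Psi$ at all unless $b\cdot y_j$ is the strict maximum or the strict minimum. For $|\zeta|\le2$, the sum defining $(e^{-i\zeta\Psi}a^*e^{i\zeta\Psi}-a^*)v$ thus has at most two nonzero terms at each point, and its squared modulus is at most
\[\frac2n\sum_{j=1}^n(e^{2|b\cdot y_j|}-1)^2|g_0(y_j)|^2\,\big|v\big((y_l)_{l\ne j}\big)\big|^2.\]
We integrate, use~\eqref{eq:kernels}, and take adjoints for the annihilation part. Uniformly over the chaoses, this gives
\begin{equation}\label{eq:comm}
\big\|e^{-i\zeta\Psi}Z_0e^{i\zeta\Psi}-Z_0\big\|\lesssim|b|.
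\end{equation}

\step3 Conclusion.\\
For real $\zeta$, the operator $e^{-i\zeta\Psi}\mathcal A_N(\Re k+\zeta b)e^{i\zeta\Psi}$ equals
\[\mathcal A_N(\Re k)+\Pi_N\Big(\zeta\,\Dc\Big(b-\sum_j\nabla_{y_j}\Psi\Big)+\mu\big(e^{-i\zeta\Psi}Z_0e^{i\zeta\Psi}-Z_0\big)P\Big)\Pi_N.\]
The first term is self-adjoint, and the second is bounded and holomorphic for $|\zeta|<2$. By~\eqref{eq:kernels} and $|\Psi|\le\sum_j|b\cdot y_j|$, the vectors $e^{-i\zeta\Psi}\phi$ and $e^{i\zeta\Psi}\phi'$ are also holomorphic, and the product of their norms is at most $C_\ff\delta^{-2r}$. The resulting formula for $\sigma_N$ at $\Re k+\zeta b$ therefore extends to $\zeta=i$. There the second term has norm at most $|b|(\frac13+C\mu)$, by~\eqref{eq:third} and~\eqref{eq:comm}. It remains to let $N\uparrow\infty$.
\end{proof}

\subsection{Interpolation}
For a base symbol $c$, let $\Nc_c(\delta)$ be the set of even $f\in\X$ with
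\[\|f-c\|\le\Lambda\delta,\qquad|f-c|\le\Lambda\delta(\sqrt c+\delta)\quad\text{on }\R^d.\]
The next bound is the main estimate of the paper. Its growth rate vanishes linearly with $\delta$, which is what allows us to treat covariances that are not analytic.

\begin{prop}\label{prop:main}
For every $\e>0$ there are $\mu_\e,\delta_\e>0$ with the following property. If $c$ is a base symbol, $0\le\delta\le\delta_\e$, $f_{00}\in\Nc_c(\delta)$, $|\Im k|\le\Lambda\delta$ and $0\le\mu\le\mu_\e$, then
\[|\sigma(t,k,\mu;\ff)|\le C_\ff(1+t)^{2r}\exp\Big(t\big(\tfrac13|\Im k|+\e\delta\big)\Big).\]
\end{prop}

\begin{proof}
Let $\delta>0$. Write $f_{00}-c=D_1+iD_2$, with $D_1,D_2\in\X$ even and real on $\R^d$, and consider
\[f^w=c+D_1+\frac w\delta D_2+\Lambda_2(\delta^2+w^2),\qquad w\in\C.\]
Then $f^{i\delta}=f_{00}$. For real $w$, we have on $\R^d$
\[|D_1|+\frac{|w|}\delta|D_2|\le\Lambda(\delta+|w|)(\sqrt c+\delta)\le c+C(\delta^2+w^2).\]
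We may thus fix $\Lambda_2$ so that $f^w\ge(\Lambda\Lambda_1\delta)^2$ for real $w$. Next we fix $w_0>0$ so that $\|f^w-c\|\le s_*$ whenever $\delta,|w|\le w_0$.

Let $F(w)$ be the value of $\sigma$ when $f_{00}$ is replaced by $f^w$, and let $\delta$ be small. On the half-disc $\{|w|\le w_0,\ \Im w\ge0\}$, we bound $F$ by Lemma~\ref{lem:real} on the diameter, and by Lemma~\ref{lem:complex} with some $\e'$ on the arc. The harmonic measure of the arc at $i\delta$ is $\frac4\pi\arctan(\delta/w_0)\le2\delta/w_0$. By the two-constants theorem,
\[|F(i\delta)|\le C_\ff\,\delta^{-2r}\exp\Big(t\Big(\tfrac13|\Im k|+\Lambda\Lambda_1\mu\delta+\frac{2\delta}{w_0}(\Lambda\delta+\e')\Big)\Big).\]
The last two terms add up to at most $\e\delta$ if $\e',\mu,\delta$ are small enough. Since $\Nc_c(\delta)$ increases with $\delta$, we may halve $\delta_\e$ and apply this with $\delta+\delta_\e/(1+t)$ in place of $\delta$.
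\end{proof}

\section{Boundary values of the reduced resolvent}\label{sec:res}
From now on $Z_0=V$, and $(V,Z_1,\ldots,Z_r)$ is a real stationary Gaussian field, possibly on a larger probability space. For $\tau>0$, let $\ff_\tau$ be the symbol of
\[\big(\tau V(\tau\cdot),Z_1(\tau\cdot),\ldots,Z_r(\tau\cdot)\big),\]
and let $c_\tau$ be its entry $(0,0)$. Rescaling times and momenta in the series gives
\begin{equation}\label{eq:scale}
\sigma(\tau t,k,\mu;\ff_1)=\sigma(t,\tau k,\mu;\ff_\tau).
\end{equation}
We call the field \emph{smooth} if $\tau\mapsto\ff_\tau$ is a smooth map from $[\frac14,4]$ to symbols. We call it \emph{analytic} if this map also extends holomorphically to $\{|\tau-1|<\theta_1\}$, where $\theta_1=\frac1{10}\min\{\theta,1\}$.

The main example is $Z_j=V(\cdot+x_j)$. Up to powers of $\tau$, the dilated covariances are then $\Cc(\tau x+x_j-x_l)$, with $x_0=0$. This field is smooth under (H) and analytic under~(A), whatever the points $x_j$.

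\begin{prop}\label{prop:res}
Assume \emph{(H)} and let $0<\varrho<1$. There are $\lambda_0,\eta_0>0$, depending only on $\Cc$ and $\varrho$, such that the function
\[R(\kappa,k,\lambda)=\E\Big[\phi'\,\big(\Pi((k+\pp)^2+\lambda V)\Pi-\kappa^2\big)^{-1}\phi\Big]\]
has the following properties on the convex set
\[\Oc=\big\{(\kappa,k,\lambda)\in\C\times\R^d\times\R:\ \tfrac13|k|+\varrho\le\Re\kappa\le\varrho^{-1},\ 0<\Im\kappa\le\eta_0,\ |\lambda|\le\lambda_0\big\}.\]
\begin{enumerate}[(i)]
\item If the field is smooth, all derivatives of $R$ are bounded on $\Oc$.
\item If the field is analytic, $R$ extends to $|\Im\kappa|\le\eta_0$ as a bounded continuous function, holomorphic in $\kappa$.
\end{enumerate}
The bounds depend on $Z_1,\ldots,Z_r$ only through $r$ and bounds on $\ff_\tau$ and its derivatives.
\end{prop}

\begin{proof}
For real $q$, the function $s\mapsto c_s(q)$ is nonnegative with bounded second derivative on $[\frac14,4]$. Hence $|\partial_sc_s|\lesssim\sqrt{c_s}$ on $\R^d$ for $s\in[\frac12,2]$. Set $\Lambda_0=2+\sup_s\|\partial_s^2c_s\|$. We fix $\Lambda\ge3/\varrho$ so large that these $c_s$ are base symbols and that, for real $v,\varphi$ and even $g\in\X$,
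\begin{equation}\label{eq:member}
|v|+|\varphi|\le\delta\le1,\ \ \|g\|\le\Lambda_0\delta^2\quad\Longrightarrow\quad e^{2i\varphi}(c_s+iv\partial_sc_s+g)\in\Nc_{c_s}(\delta).
\end{equation}
The phase of $\mu$ can be absorbed in $Z_0$. Proposition~\ref{prop:main} thus applies to complex $\mu$ by means of~\eqref{eq:member}, with $\varphi=\arg\mu$ modulo $\pi$. We use it with $\e=\varrho/4$, and we take $\lambda_0=\frac12\varrho\mu_\e$ and $\eta_0\le\frac14\varrho\delta_\e$. Writing $\vartheta=|\arg\kappa|$, we have
\begin{equation}\label{eq:theta}
\vartheta\le\tfrac14\delta_\e,\qquad\e\vartheta\le\tfrac14|\Im\kappa|.
\end{equation}

\step1 Proof that on $\Oc$,
\begin{equation}\label{eq:laplace}
R(\kappa,k,\lambda)=\frac i\kappa\int_0^\infty e^{i\kappa t}\sigma(t,k,\lambda/\kappa;\ff_1)\,dt.
\end{equation}
By symmetry and continuity we may assume $\lambda>0$. Consider the sector $0<|\mu|\le\mu_\e$, $-\vartheta\le\arg\mu\le\vartheta/2$, which contains $\lambda/\kappa$. On this sector, Proposition~\ref{prop:main} gives $|\sigma(t,k,\mu;\ff_1)|\le C_\ff(1+t)^{2r}e^{\e\vartheta t}$. By~\eqref{eq:theta}, the function $I(\mu)=\frac i\kappa\int_0^\infty e^{i\kappa t}\sigma(t,k,\mu;\ff_1)\,dt$ is continuous there and holomorphic in the interior.

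On the range of $\Pi_N$, set
\[T_N(\mu)=\Pi_N\big((k+\pp)^2+\kappa\mu V\big)\Pi_N-\kappa^2.\]
In the sector, the imaginary part of $(\kappa\mu)^{-1}T_N(\mu)$ is at most $-\Im(\kappa/\mu)<0$. So $T_N(\mu)^{-1}$ exists and is bounded uniformly in $N$, locally uniformly in $\mu$. For real $\mu$, identity~\eqref{eq:elim} gives
\[\E[\phi'\,T_N(\mu)^{-1}\phi]=\frac i\kappa\int_0^\infty e^{i\kappa t}\sigma_N(t)\,dt\longrightarrow I(\mu),\]
since $|\sigma_N|\le\|\phi\|\|\phi'\|$. By Vitali's theorem, the convergence holds in the interior of the sector.

Finally, let $\psi$ be a centered finite sum of chaoses in the domain of $\pp^2$, and set $\psi'=(\Pi((k+\pp)^2+\lambda V)\Pi-\kappa^2)\psi$. For large $N$ we have $T_N(\mu)^{-1}\psi'=\psi+O(|\kappa\mu-\lambda|)$, uniformly in $N$. Such vectors $\psi'$ are dense in the range of $\Pi$, by essential self-adjointness. Hence $\E[\phi'\,T_N(\mu)^{-1}\phi]\to R$ as $N\uparrow\infty$ and $\mu\to\lambda/\kappa$, which proves~\eqref{eq:laplace}.

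\step2 Decay of the dyadic pieces.\\
For $\chi\in C^\infty_c(\frac12,2)$ and $T\ge1$, set
\[I_T=\int\chi(t/T)\,e^{i\kappa t}\sigma(t,k,\lambda/\kappa;\ff_1)\,dt.\]
We claim that $\sup_\Oc|I_T|\le C_NT^{-N}$ for all $N$. Fix $N\ge2$ and let $T$ be large in terms of~$N$. On the rectangle of all $\tau=s+iv$ with $\frac12\le s\le2$ and $0\le v\le T^{-1/2}$, define
\[\widetilde\ff_\tau=\sum_{n=0}^N\frac{(iv)^n}{n!}\partial_s^n\ff_s,\qquad\Theta(\tau)=\sigma(T,\tau k,\lambda/\kappa;\widetilde\ff_\tau),\]
and define $\widetilde\chi$ from $\chi$ in the same way. Both $\bar\partial\widetilde\ff$ and $\bar\partial\widetilde\chi$ are $O_N(v^N)$.

With $\delta=v+\vartheta+1/T$, property~\eqref{eq:member} applies to $\widetilde\ff_\tau$, and also to any perturbation of it of norm at most $T^{-2}$. Moreover, by~\eqref{eq:theta},
\[-(v\Re\kappa+s\Im\kappa)+\tfrac13v|k|+\e(v+\vartheta)\le-\tfrac12\varrho v.\]
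Proposition~\ref{prop:main} and Cauchy's estimate in the symbol therefore give
\[|e^{i\kappa T\tau}\Theta|\le C_NT^{2r}e^{-\frac12\varrho Tv},\qquad|e^{i\kappa T\tau}\bar\partial\Theta|\le C_Nv^NT^{2r+2}e^{-\frac12\varrho Tv}.\]
By~\eqref{eq:scale}, $I_T$ is $T$ times the integral of $\widetilde\chi\,e^{i\kappa T\tau}\Theta$ over the bottom side of the rectangle. Green's formula yields
\[|I_T|\le C_NT^{2r+3}\Big(e^{-\frac12\varrho\sqrt T}+\int_0^\infty v^Ne^{-\frac12\varrho Tv}\,dv\Big)\le C_NT^{2r+2-N}.\]

\step3 Proof of (i).\\
The function $I_T$ is holomorphic in $(\kappa,k,\lambda)$. For large $T$, it is $O(T^{2r+1})$ on the complex $T^{-2}$-neighborhood of $\Oc$. Indeed, near a point of $\Oc$ with $|\lambda|\le1/T$, this follows from~\eqref{eq:crude}. Near any other point, the argument of $\lambda/\kappa$ changes by $O(1/T)$, and Proposition~\ref{prop:main} applies with $\delta=\vartheta+C/T$.

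Cauchy's estimates give $\|I_T\|_{C^j(\Oc)}\le C_jT^{2r+1+2j}$. By Step~2 and the inequality $\|\cdot\|_{C^j}^2\lesssim_j\|\cdot\|_{C^0}\|\cdot\|_{C^{2j}}$, all these norms decay faster than any power of $T$. We conclude by inserting a dyadic partition of unity in~\eqref{eq:laplace}. The contribution of bounded times is holomorphic by~\eqref{eq:crude}.

\step4 Proof of (ii).\\
For each $t_0>0$, the function $t\mapsto\sigma(t_0,tk/t_0,\mu;\ff_{t/t_0})$ is holomorphic for $|t-t_0|<\theta_1t_0$. By~\eqref{eq:scale}, these functions agree on overlaps and continue $t\mapsto\sigma(t,k,\mu;\ff_1)$ to a sector. There is $v_1>0$, depending only on $\Cc$ and $\varrho$, such that~\eqref{eq:member} applies to $c_{1+iv}$ for $0\le v\le v_1$, with $\delta=v+\vartheta\le\delta_\e$. For such $v$ and $t\ge0$, Proposition~\ref{prop:main} and~\eqref{eq:theta} give
\[\big|e^{i\kappa(1+iv)t}\sigma((1+iv)t,k,\lambda/\kappa;\ff_1)\big|\le C_\ff(1+t)^{2r}\exp\Big(-t\big(\tfrac34\varrho v+\Im\kappa-\tfrac14|\Im\kappa|\big)\Big).\]
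For $\Im\kappa>0$, we can thus rotate the path in~\eqref{eq:laplace} to the ray $(1+iv_1)\R_+$. On this ray the integral converges uniformly for $|\Im\kappa|\le\eta_0$, provided that $\eta_0\le\frac14\varrho v_1$.
\end{proof}

\section{Spectral and dynamical consequences}\label{sec:proofs}
The full resolvent is recovered from the Feshbach--Schur formula. Omitting the indices $k,\lambda$, it reads
\begin{equation}\label{eq:fesh}
\big\langle\phi',(H-z)^{-1}\phi\big\rangle=R^{\phi',\phi}(z)-\frac{\big(\overline{\E\phi'}-\lambda R^{\phi',V}(z)\big)\big(\E\phi-\lambda R^{V,\phi}(z)\big)}{F(z)},
\end{equation}
where $F(z)=z+\lambda^2\Sigma(z)$.

\subsection{Proof of Theorem~\ref{th:LAP}}
By linearity it suffices to consider monomials $\phi,\phi'$. Item~(i) is then Proposition~\ref{prop:res}(i) with $\kappa=\sqrt{|k|^2+z}$, since $E>-\frac89|k|^2$ means that $\sqrt{|k|^2+E}>\frac13|k|$.

Let $K\subset\R^d\setminus\{0\}$ be compact. As $V$ and $-V$ have the same law, $\Sigma_{k,\lambda}$ is even in $\lambda$. Item~(i) therefore gives, for $k\in K$ and small real $E$,
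\begin{equation}\label{eq:Sigma}
\Sigma_{k,\lambda}(E+i0)=i\alpha_k-\beta_k+O(|E|+\lambda^2).
\end{equation}
Hence there is $r_0>0$ such that $\Im F\gtrsim\lambda^2$ on $[-r_0,r_0]$ for small $\lambda$. Together with $F(E)=E+O(\lambda^2)$, this shows that
\begin{equation}\label{eq:Flow}
|F(E+i0)|\gtrsim|E|+\lambda^2
\end{equation}
on $[-r_0,r_0]$, and also for all $(k,E)\in S$ with $k\in K$. By~\eqref{eq:fesh}, for $\lambda>0$ the resolvent has continuous boundary values on the dense set $\Pc(\Omega)$. This implies~(ii).\qed

\subsection{Proof of Theorem~\ref{th:decay}}
We begin with (ii). On $[-r_0,r_0]$, the spectral measure of the vector $1$ has density $-\frac1\pi\Im F^{-1}$. Let $\Sigma_n$ be the Taylor polynomial of degree $n+1$ of $\Sigma(\cdot+i0)$ at $0$, and set $F_n(z)=z+\lambda^2\Sigma_n(z)$. For small $\lambda$, Rouch\'e's theorem shows that $F_n$ has a single zero $z_*$ in $\{|z|\le2r_0\}$. By~\eqref{eq:Sigma}, it has the stated expansion. On this disc, $F_n(z)=(z-z_*)(1+O(\lambda^2))$. In particular $F_n$ satisfies~\eqref{eq:Flow}, and
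\[\frac1{F_n(z)}=\frac{a_*}{z-z_*}+O(\lambda^2),\qquad a_*=\frac1{F_n'(z_*)}=1+O(\lambda^2),\]
with a holomorphic remainder. Next, we write
\[\frac1F-\frac1{F_n}=\lambda^2\,\frac{\Sigma_n-\Sigma}{FF_n}.\]
For $j\le n$, the $j$th derivative of this expression is $O(\lambda^2(|E|+\lambda^2)^{n-j})$, by~\eqref{eq:Flow}. Integrating by parts $n$ times, we find
\[\big\langle1,e^{-itH}\chi(H)1\big\rangle=\frac1\pi\int e^{-itE}\chi(E)\,\Im\frac{a_*}{z_*-E}\,dE+O\big(\lambda^2(1+t)^{-n}\big).\]
For $t>0$, the same integral without $\chi$ equals $a_*e^{-itz_*}$, by residues. On the support of $1-\chi$ we have
\[\Im\frac{a_*}{z_*-E}=-\frac{\Im a_*}E+\Im\frac{a_*z_*}{E(z_*-E)}.\]
The Fourier transform of $(1-\chi)/E$ is bounded and decays rapidly, and $\Im a_*$ and $z_*$ are $O(\lambda^2)$. Removing $\chi$ thus costs $O(\lambda^2(1+t)^{-n})$, which proves~(ii).

For (i), we may assume that $\lambda$ is small, and we use (ii) with $n=0$. Since $|1-\chi(E)|\lesssim E^2$ and $\|H1\|^2=\lambda^2\Cc(0)$, the cut-off can be removed at the cost $O(\lambda^2)$. In addition,
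\[\big|a_*e^{-itz_*}-e^{-\lambda^2t(\alpha_k+i\beta_k)}\big|\lesssim\lambda^2+\lambda^4te^{-\frac12\lambda^2t\alpha_k}\lesssim\lambda^2.\]
As for optimality, we have $|\langle1,e^{-itH}1\rangle-1|\le\frac12\lambda^2t^2\Cc(0)$. At $t=\alpha_k/\Cc(0)$, the error in~(i) is therefore at least $\frac12\lambda^2\alpha_k^2/\Cc(0)-O(\lambda^4)$.\qed

\subsection{Proof of Theorem~\ref{th:LRC}}
By Proposition~\ref{prop:res}(ii), there are $r_0,\lambda_0>0$, independent of $\phi$ and $\phi'$, such that $R^{\phi',\phi}_{k,\lambda}$ extends holomorphically to $\{|z|<2r_0\}$. The extension is bounded and continuous in $(k,\lambda)\in K\times[0,\lambda_0]$. After decreasing $\lambda_0$, Rouch\'e's theorem shows that $F$ has a single zero $z_{k,\lambda}$ in $\{|z|\le r_0\}$. This zero is simple and continuous in $(k,\lambda)$, and its expansion follows from~\eqref{eq:Sigma}. Set
\[\Psi^-_{k,\lambda}(\phi)=\frac{\E\phi-\lambda R^{V,\phi}(z_{k,\lambda})}{F'(z_{k,\lambda})},\qquad\Psi^+_{k,\lambda}(\phi')=\E\phi'-\lambda\overline{R^{\phi',V}(z_{k,\lambda})}.\]
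These linear functionals describe the residue of~\eqref{eq:fesh}, so the remainder is holomorphic in the disc. Its continuity in $(k,\lambda)$ follows from Cauchy's formula on $\{|z|=r_0\}$.\qed

\subsection{Proof of Corollary~\ref{cor:dos}}
Let $\nu_q$ be the spectral measure of $H_{q,\lambda}+|q|^2$ for the vector $1$. Summing~\eqref{eq:fiber} over an orthonormal basis of $\Ld^2([0,1]^d)$ shows that the density of states measure is $n=\int\nu_q\dbar q$. For $s\ge1$, set
\[\varphi_s(q)=1-\big(1-e^{-q^2/s^2}\big)^{3d},\qquad n_s=\int\varphi_s(q)\,\nu_q\dbar q.\]
Let $Z$ be a real Gaussian field, independent of $V$, with spectral density $s^{-4d}\varphi_s$. The field $(V,Z,Z)$ is smooth under (H) and analytic under (A), uniformly in $s$. Functionals that are linear in $Z$ are centered, and they form an invariant subspace on which $H_{0,\lambda}$ is the direct integral of the operators $H_{q,\lambda}+|q|^2$. For $\phi=\phi'=Z$, the function $R(\kappa,0,\lambda)$ is thus the Stieltjes transform of $s^{-4d}n_s$ at $\kappa^2$.

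Let $J'\subset(0,\infty)$ be a compact interval with $J$ in its interior. By Proposition~\ref{prop:res}, $n_s$ has a density with $\|n_s\|_{C^j(J')}\le C_js^{4d}$. Under (A), this density is holomorphic and $O(s^{4d})$ on a fixed complex neighborhood of $J'$.

On the other hand, $\|H_{q,\lambda}^j1\|\le C_j(1+|q|)^j$, so that $\nu_q(J')\le C_j(1+|q|)^{-2j}$ for all $j$. As $0\le1-\varphi_s\le(|q|/s)^{6d}$, we get $(n-n_s)(J')\lesssim s^{-6d}$. Interpolation between $\Ld^1$ and $C^{2j+1}$ gives $\|n_{2s}-n_s\|_{C^j(J')}\le C_js^{-d}$. Under (A), the two-constants theorem applied to a primitive gives the same bound on a fixed complex neighborhood of $J$. It remains to sum over dyadic $s$.\qed

\section{Failure of the stronger conjectures}\label{sec:fail}
\subsection{Proof of Theorem~\ref{th:fail}(i)}
The obstruction is the edge of the free spectrum. Choose a Schwartz function $u\ne0$ with $\widehat u$ supported in $K$, and let $\nu$ be the spectral measure of $H_\lambda$ for $Vu\in\Ld^2(\R^d\times\Omega)$. As $\widehat\Cc$ is analytic and nonzero, we have $c_u=\E|\int Vu|^2>0$.

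\step1 Proof that, as $t\uparrow\infty$ and $\lambda^2t\log t\to0$,
\begin{equation}\label{eq:heat}
\int e^{-tE}\,d\nu(E)=(4\pi t)^{-\frac d2}\big(c_u+o(1)\big).
\end{equation}
Let $p_t$ be the kernel of $e^{t\triangle}$, let $B$ be the associated Brownian motion, and let $\mathbf E_{x,y}$ denote the expectation for its bridge. By the Feynman--Kac formula, which is valid for Gaussian potentials~\cite{BLM}, the left-hand side of~\eqref{eq:heat} is
\[\iint\overline{u(x)}u(y)\,p_t(x-y)\,\mathbf E_{x,y}\E\big[V(x)V(y)e^{-X}\big]\,dx\,dy,\qquad X=\lambda\int_0^tV(B_s)\,ds.\]
Replacing $e^{-X}$ by $1$ gives the right-hand side of~\eqref{eq:heat}. To bound the error, let $v_1,v_2$ be the variances, given $B$, of the contributions to $X$ of the two halves of $[0,t]$. Then
\[\E|e^{-X}-1|^2\le e^{4v_1+4v_2}-1\le\tfrac12(e^{8v_1}-1)+\tfrac12(e^{8v_2}-1).\]
By the Markov property at time $t/2$, we have $p_t(x-y)\mathbf E_{x,y}(e^{8v_1}-1)\lesssim t^{-d/2}\mathbf E(e^{8v_1}-1)$, where $\mathbf E$ refers to the free motion. The same holds for $v_2$ by time reversal. Jensen's inequality and Khasminskii's lemma give
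\[\mathbf Ee^{8v_1}\le\mathbf E\exp\Big(16\lambda^2t\int_0^t|\Cc(B_s-B_0)|\,ds\Big)\le\frac1{1-C\lambda^2t\log t},\]
because $\sup_x\int_0^t(p_s*|\Cc|)(x)\,ds\lesssim\log t$ for $d\ge2$. By the Cauchy--Schwarz inequality, the error is $o(t^{-d/2})$.

\step2 Conclusion.\\
Assume (GRC). We may increase $\rho$, so let $0<\rho<\rho'<2$ and $\ell=\lambda^\rho$. The measure $\nu$ is the integral against $|\widehat u(k)|^2\dbar k$ of the spectral measures of $H_{k,\lambda}+|k|^2$ for $V$. Energies $E$ near $0$ correspond to $z=E-|k|^2$, which stays away from $z_{k,\lambda}\to0$. By (GRC) and Stone's formula, near $0$ the function $s\mapsto\nu((-\infty,s\ell])$ extends holomorphically to the strip $|\Im s|<1/(2M)$, with a bound that is polynomial in $1/\lambda$.

By~\eqref{eq:heat} with $t=\lambda^{-\rho'}$,
\[\int_{E\le-\ell}e^{-2E/\ell}\,d\nu\lesssim\exp(-\lambda^{\rho-\rho'}).\]
The above function is thus smaller than every power of $\lambda$ for $s\in[-2,-1]$. By the two-constants theorem, so is its value at $s=d$. Splitting the integral at $-\ell$ and $d\ell$, we get
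\[\int e^{-2E/\ell}\,d\nu\le o(\ell^{d/2})+e^{-d}\int e^{-E/\ell}\,d\nu.\]
By~\eqref{eq:heat}, this means that $2^{-d/2}\le e^{-d}$, which is false.\qed

\subsection{Proof of Theorem~\ref{th:fail}(ii)}
We show that (LRC) would bound the $n$th perturbative coefficient of the self-energy by $n^{Cn}$ below the real axis, while long chains of covariance lines make it as large as $e^{cn^2}$. Write $\Sigma(z;\Cc)$ for $\Sigma_{k,1}(z)$ when the covariance is $\Cc$, and set $\kappa=\sqrt{|k|^2+z}$.

\step1 Reduction to a uniform bound.\\
For an integer $M>2/|k|^2$, let $\Delta=\{|z|<1/M\}$. Let $\Yc_M$ be the set of $\Cc\in\Yc$ such that, for all $0\le s\le1/M$, the function $\Sigma(\cdot;s\Cc)$ extends holomorphically to $\Delta$ with modulus at most~$1$.

Assume that (LRC) holds for $\Cc$. Then~\eqref{eq:fesh} with $\phi=\phi'=1$ gives
\[-z-\Sigma(z;\lambda^2\Cc)=\frac{z_\lambda-z}{a_\lambda+(z_\lambda-z)\zeta_\lambda(z)}.\]
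By continuity at $\lambda=0$, we have $z_\lambda\to0$, $a_\lambda\to1$, and $\zeta_\lambda\to0$ uniformly near $0$. So $\Cc\in\Yc_M$ for some $M$.

For $\Im z>0$, the value $\Sigma(z;\Cc)$ is continuous in $\Cc$. Indeed, if all fields are realized as $\widehat\Cc^{1/2}\xi$ with the same white noise, the operators converge on a common core. By Montel's theorem, $\Yc_M$ is closed. It thus suffices to show that it has empty interior. Suppose on the contrary that there are $\Cc_*\in\Yc$, $j_0\ge0$ and $\rho>0$ such that $\Cc_*+D\in\Yc_M$ for all $D\in\Yc$ with $\|D\|_{C^{j_0}}\le\rho$.

\step2 Bounds on the coefficients.\\
Fix a closed disc $\Delta_+\subset\Delta\cap\{\Im z>0\}$. Call a sequence of functions $F_n$ on $\Delta_+$ \emph{tame} if there are holomorphic functions $\widetilde F_n$ on $\Delta$ such that, for large $n$,
\[\sup_\Delta|\widetilde F_n|\le n^{Cn},\qquad\sup_{\Delta_+}|F_n-\widetilde F_n|\le n^{Cn}e^{-n^3}.\]
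Uniform tameness is preserved by linear combinations of total weight $n^{Cn}$.

We shall use Lagrange interpolation at the $N=n^3$ Chebyshev nodes of an interval $[0,\ell]$. These nodes are at least $\ell/(CN^2)$. By Markov's inequality for polynomials, the $j$th coefficient of a polynomial of degree $<N$ is a linear combination of its values at the nodes, with total weight at most $CN(2N^2/\ell)^j$.

The field $V$ has norm $O(\sqrt j)$ on the $j$th chaos. Iterating the resolvent identity therefore gives, on $\Delta_+$ and for bounded $\Cc(0)$,
\[\Sigma(z;s\Cc)=\sum_{j<N}s^jS_j(z;\Cc)+O\big((C_1Ns)^N\big).\]
The coefficient $S_n$ is a sum over the pairings of $2n$ ordered vertices in which each of the $2n-1$ gaps lies under some pair:
\[S_n(z;\Cc)=\sum_{\text{pairings}}\int\prod_{i=1}^{2n-1}\frac1{(k+Q_i)^2-\kappa^2}\prod_{j=1}^n\widehat\Cc(q_j)\dbar q_j.\]
Here $Q_i$ is the sum of the momenta $q_j$ of the pairs above the $i$th gap. Interpolating with $\ell=1/(eC_1N)$, we see that $S_n(\cdot;\Cc_*+D)$ is tame, uniformly in $D$ as in Step~1.

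Let $S_n(D_1,\ldots,D_n)$ be the sum over all ways of assigning the functions $D_j$ bijectively to the pairs. It equals
\[\sum_{I\subset\{1,\ldots,n\}}(-1)^{n-|I|}S_n\Big(\cdot\,;\Cc_*+\sum_{j\in I}D_j\Big).\]
By multilinearity, it is tame whenever each $D_j$ is a combination, with bounded complex coefficients, of four elements of $\Yc$ with $C^{j_0}$ norms at most $n^C$.

\step3 Isolating the chains.\\
Let $n=2h+1$ and let $\nn$ be a unit vector orthogonal to $k$. Let $h+1$ of the vectors $y_1,\ldots,y_n$ be equal to $\frac h{h+1}\nn$, and the others to $-\nn$. Their sum is zero. Since $h$ and $h+1$ are coprime, every nonempty proper subsum has length at least $1/n$.

Fix a nonnegative $b_0\in\Yc$ supported in the unit ball, with $\int b_0=1$ and $|\widehat b_0(q)|\lesssim e^{-|q|^{1/2}}$; the autocorrelation of a suitable Gevrey bump will do. Set $b=n^9b_0(n^3\cdot)$. For $n^{14}\le\omega\le n^{21}$, define
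\[D_j(x)=b(x-y_j)e^{i\omega\nn\cdot x}+b(x+y_j)e^{-i\omega\nn\cdot x}.\]
This function is even, and $|\widehat D_j|$ is dominated by the Fourier transform of $D_0=2b\cos(\omega\nn\cdot x)$. So $D_0\pm\Re D_j$ and $D_0\pm\Im D_j$ belong to $\Yc$, and $S_n(D_1,\ldots,D_n)$ is tame.

Expand each $D_j$ into its two terms. Each pair then has momentum $\pm\omega\nn+q$, with $q$ integrated against $\widehat b$ times a phase that does not depend on $\omega$. Discarding the regions $|q|>n^{11}$ costs $n^{Cn}e^{-n^4}$ on $\Delta_+$. In what remains, $Q_i=m_i\omega\nn+O(n^{12})$, with integers satisfying $m_0=m_{2n}=0$ and $m_i-m_{i-1}=\pm1$.

If $m_i\ne0$, the $i$th propagator is $\omega^{-2}$ times a function of $1/\omega$ that is holomorphic and bounded for $|1/\omega|\le n^{-13}$, with value $m_i^{-2}$ at $0$. This happens at least for the $n$ odd indices. Hence
\[\omega^{2n}S_n(D_1,\ldots,D_n)=A_n(1/\omega)+O(n^{Cn}e^{-n^4}),\]
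where $A_n$ is holomorphic and bounded by $n^{Cn}$ on that disc. On $[0,n^{-14}]$, it is within $n^{Cn}n^{-N}$ of a polynomial of degree $<N$. Interpolating with $\ell=n^{-14}$, we find that $A_n(0)$ is tame.

Only the terms with $m_i=0$ for all even $i$ contribute to $A_n(0)$. In these terms, the odd propagators are replaced by $1$. We restore the discarded regions and pass to position space. The vertices $2i-1$ and $2i$ then merge into one point $x_i$, which carries the head of one pair and the tail of one pair, in either order. The pairs thus define a permutation $\pi$ of the $n$ points. By the choice of the $y_j$, a term vanishes unless $\pi$ is a single cycle. Conversely, in a single cycle every gap lies under a pair. So the sequence
\[B_n=2^n\sum_{\pi,j}\int_{x_1=0}e^{-ik\cdot x_n}\prod_{i=1}^nb\big(x_{\pi(i)}-x_i-y_{j(i)}\big)\prod_{i=1}^{n-1}\frac{e^{i\kappa|x_{i+1}-x_i|}}{4\pi|x_{i+1}-x_i|}\,dx_2\ldots dx_n\]
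is tame, where $\pi$ runs over the $n$-cycles and $j$ over all permutations.

\step4 Conclusion.\\
On the support of each integrand, the $x_i$ lie within $n^{-2}$ of fixed points on the line $\R\nn$, and their mutual distances are between $1/(2n)$ and $n$. In particular $k\cdot x_n=O(n^{-2})$, and the length $\sum_i|x_{i+1}-x_i|$ varies by $O(1/n)$ within each term. The integral of the product of the $b$'s is $b^{*n}(0)$. This is at most $Cn^9$. It is also at least $1$, because $b^{*n}$ is positive definite, has integral $1$, and is supported in a ball of radius $n^{-2}$.

Let $L_n\le n^2$ be the largest length that occurs. We have $L_n\gtrsim n^2$: place all the positive $y_j$ consecutively around the cycle, and visit alternately the leftmost and the rightmost of the remaining points. The entire function $f_n(\kappa)=e^{-i\kappa L_n}B_n$ satisfies
\[\sup_{\Im\kappa\le0}|f_n|\le n^{Cn},\qquad\Re f_n(-i)\ge n^{-Cn},\]
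since at $\kappa=-i$ all integrands have argument $O(n^{-2})$. By the two-constants theorem, $\sup|f_n|\ge n^{-C'n}$ on any fixed disc in the lower half-plane. Consequently, $\sup|B_n|\ge e^{cn^2}$ for some $c>0$ on a fixed closed disc in $\Delta\cap\{\Im z<0\}$.

However, $B_n$ is tame and $|B_n|\le e^{Cn^2}$ on $\Delta$. By the two-constants theorem again, $B_n-\widetilde B_n\to0$ on compact subsets of $\Delta$, so that $|B_n|\le n^{Cn}$ there. This is a contradiction.\qed

\end{document}
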